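\documentclass[reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\be}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\gep}{\varepsilon}
\newcommand{\go}{\omega}
\newcommand{\gl}{\lambda}
\newcommand{\dd}{\,\mathrm d}
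\DeclareMathOperator{\dist}{dist}

\title[The volume exponent is at most $2/3$]{Brownian motion in a Poissonian potential:\\ the volume exponent is at most $2/3$ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Brownian motion in $\R^d$, $d\ge2$, killed at a constant positive rate and by a Poissonian field of soft isotropic traps of bounded range. It is conditioned to reach a hyperplane or a ball at distance $L$. We prove that the volume exponent is at most $2/3$, and that the logarithm of the survival probability stays within $L^{1/3+o(1)}$ of a linear function of $L$. These are the values predicted in the plane. The previous bounds for this model were $3/4$ and $1/2$. Both results follow from a third one: as the target moves along a sphere, the logarithm of the survival probability has at most Brownian increments.

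\medskip\noindent\textsc{Résumé.}
On considère un mouvement brownien dans $\R^d$, $d\ge 2$, tué à taux constant positif et par des pièges poissoniens mous, isotropes et de portée bornée. Il est conditionné à atteindre un hyperplan ou une boule à distance $L$. On démontre que l'exposant de volume vaut au plus $2/3$, et que le logarithme de la probabilité de survie s'écarte d'une fonction linéaire de $L$ d'au plus $L^{1/3+o(1)}$. Ce sont les valeurs prédites dans le plan.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the shape of a Brownian path that has to cross a field of traps. The traps are centered at the points of a Poisson process in $\R^d$ and add up to a random potential $V\ge0$. The path is killed at rate $\gl+V$, with $\gl>0$, and is conditioned to arrive alive at a target at distance $L$. The target is either a hyperplane (point-to-plane model) or a unit ball (point-to-point model). The standard reference is Sznitman's monograph \cite{S2}. For large $L$, the path should wander at distance $L^\xi$ from the straight line, and the logarithm of the survival probability should fluctuate on a scale $L^\chi$. The number $\xi$ is called the volume exponent.

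\medskip

Without traps, $\xi=1/2$. With traps, the prediction for $d=2$ is $\xi=2/3$ and $\chi=1/3$ \cite{HHF,KPZ}, and neither exponent is expected to increase with the dimension. The planar values have been established for directed models that have an exact solution or an explicit stationary state \cite{J,Sep,BQS}. No such structure is known here. For the potential truncated at a fixed height, Sznitman proved $\chi\le1/2$ \cite{S1}, and W\"uthrich deduced $\xi\le3/4$ in every dimension \cite{W1,W3}. W\"uthrich also obtained $\xi\ge3/5$ in the plane \cite{W2}. The same two upper bounds are classical for first-passage percolation and directed polymers \cite{Kes,NP,Me}. They rest on martingale inequalities that charge one unit of variance to each unit of length of the path.

\medskip

Lacoin \cite{L1,L2} studied traps whose radii have a power-law tail. He showed that the volume exponent can then exceed $3/4$, and he computed it for some values of the parameters. For traps of bounded range, we know of no improvement on $3/4$. The closest progress concerns rotation invariant first-passage percolation. There, an induction on scales gives $\chi\le1/2-\gep$ for some small $\gep>0$; see Basu, Sidoravicius and Sly \cite{BSS} for the plane and Armstrong and Bou-Rabee \cite{AB} for every dimension.

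\medskip

Here we prove the upper half of the planar prediction, $\xi\le2/3$ and $\chi\le1/3$. The proof works in every dimension and for every strength of the disorder.

\medskip

We follow the heuristic of Huse, Henley and Fisher \cite{HHF}. Suppose that moving the target sideways by $h$ changes the logarithm of the survival probability by at most $\sqrt h$. A detour at distance $h$ from the straight line costs $h^2/L$, so it can only pay off if $h\le L^{2/3}$. The work lies in proving the square root bound. Moving the target along a sphere amounts to rotating the traps. Differentiating in the angle produces an antisymmetric expression in two paths, which live in the same environment and end at the two targets. A trap that affects both paths in the same way does not contribute to this expression, and neither does a trap that affects only one of them. What remains is the place where the two paths separate. An inequality from potential theory, valid for every bounded potential, shows that there is in effect only one such place.

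\section{Model and result}

Fix $d\ge2$, $\gl>0$ and $A\ge2$. We write $B(x,r)$ for the closed ball and $B(x):=B(x,1)$. Let $\nu$ be a finite measure on $\R_+$, and let $\go=\{(\go_i,r_i)\}$ be a Poisson process on $\R^d\times\R_+$ with intensity $\dd x\,\nu(\mathrm dr)$ and law $\bbP$. A trap with mark $r$ has shape $W_r$. We assume that $(r,x)\mapsto W_r(x)$ is measurable, that each $W_r$ is radial, and that
\begin{equation}
0\le W_r\le A\,\ind_{B(0,A-1)},\qquad \int_{\R^d}|\nabla W_r|\le A,
\end{equation}
where the integral denotes the total variation. Given $M_0\in(0,\infty]$, the potential is
\begin{equation}
V(x):=\min\Big(\sum_i W_{r_i}(x-\go_i),\,M_0\Big).
\end{equation}
Any bounded, compactly supported, radially non-increasing shape is allowed if $A$ is large enough. The case $M_0=\infty$ is the usual Poissonian potential, and $M_0<\infty$ is the truncated one. The shapes $W_r=r^{-\gamma}\ind_{B(0,r)}$ of \cite{L1,L2} are covered when $\nu$ is carried by a bounded interval $[1,r_0]$.

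\medskip

Let $\bP_x$ be the law of a standard Brownian motion $(B_t)$ started at $x$, and let $T_F$ be the hitting time of a closed set $F$. Set $\cH_L:=\{L\}\times\R^{d-1}$. The survival probabilities of the two models are
\begin{equation}
Z_L:=\bE_0\Big[e^{-\int_0^{T_{\cH_L}}(\gl+V(B_t))\dd t}\Big],\qquad
Z(x,y):=\bE_x\Big[e^{-\int_0^{T_{B(y)}}(\gl+V(B_t))\dd t};\ T_{B(y)}<\infty\Big].
\end{equation}
We call the exponential the \emph{weight} of the path. The weight of a set of paths is the corresponding expectation restricted to that set. Dividing by $Z_L$ and $Z(x,y)$ gives the laws $\mu_L$ and $\mu_{x,y}$ of the surviving path.

As in \cite{L2}, consider the tube
\begin{equation}
\cC_y^\xi:=\{z\in\R^d:\ \dist(z,[0,y])\le|y|^\xi\}.
\end{equation}
Let $\cA_y^\xi$ be the event that the path stays in $\cC_y^\xi$ until $T_{B(y)}$. Let $\cA_L^\xi$ be the event that it stays in $\cC^\xi_{L\be_1}$ until $T_{\cH_L}$, where $\be_1=(1,0,\dots,0)$. The upper volume exponent is
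\begin{equation}
\xi_1:=\inf\Big\{\xi:\ \lim_{L\to\infty}\bbE\big[\mu_L(\cA_L^\xi)\big]=1\Big\}.
\end{equation}
An event depending on $L$ holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(L^{-n})$ for every $n$.

\begin{theorem}\label{th:plane}
There is $c>0$ such that for every $\xi\in(2/3,1)$, with overwhelming probability,
\begin{equation}
\mu_L(\cA_L^\xi)\ge1-\exp(-cL^{2\xi-1}).
\end{equation}
In particular $\xi_1\le2/3$.
\end{theorem}

The point-to-point model obeys the same bound.

\begin{theorem}\label{th:point}
There is $c>0$ such that for every $\xi\in(2/3,1)$ and $|y|=L$, with overwhelming probability,
\begin{equation}
\mu_{0,y}(\cA_y^\xi)\ge1-\exp(-cL^{2\xi-1}).
\end{equation}
\end{theorem}

The next result controls both the random and the deterministic part of the error in the shape theorem.

\begin{theorem}\label{th:fluct}
There is a constant $\alpha_\gl\in(0,\infty)$, the Lyapunov exponent, such that for every $\gep>0$ and $|y|=L$, with overwhelming probability,
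\begin{equation}
|\log Z(0,y)+\alpha_\gl L|\le L^{1/3+\gep}\qquad\text{and}\qquad|\log Z_L+\alpha_\gl L|\le L^{1/3+\gep}.
\end{equation}
The variances of $\log Z(0,y)$ and $\log Z_L$ are at most $L^{2/3+\gep}$ for large $L$.
\end{theorem}

Behind these three theorems is a bound on transversal increments.

\begin{theorem}\label{th:incr}
Let $\gep>0$. With overwhelming probability, for all $y,y'$ with $|y|=|y'|=L$,
\begin{equation}
|\log Z(0,y)-\log Z(0,y')|\le L^\gep(1+|y-y'|)^{1/2}.
\end{equation}
If $M_0<\infty$, then moreover
\begin{equation}
\sup_{|y|=|y'|\ge1}\bbE\exp\bigg(\frac{|\log Z(0,y)-\log Z(0,y')|}{(1+|y-y'|)^{1/2}}\bigg)<\infty.
\end{equation}
\end{theorem}

\begin{rem}
Two questions remain open. First, we do not prove the matching lower bound $\xi\ge2/3$ in the plane. Our argument bounds the size of the contribution of the place where two paths separate, but it does not give its sign, because the paths may be running backwards there. Second, our constants grow at least exponentially with the range $A$, so radii with a power-law tail are not covered. Some restriction is necessary, since the volume exponent exceeds $2/3$ when the tail is heavy enough \cite{L1}.
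\end{rem}

Several ingredients have precedents. Poisson integration by parts is used for directed polymers by Comets and Yoshida \cite{CY}. Gu and Quastel \cite{GQ} combine Gaussian integration by parts with a cancellation between polymers in the same environment, to prove the invariance of white noise for the KPZ equation. Links between the covariance of the free energy and the coalescence of paths appear for solvable models in \cite{GQX,RSZZ}. The determinant in Lemma \ref{lem:fork} is suggested by the path switching argument of Karlin and McGregor \cite{KM}. The passage from fluctuations to tubes, by comparing targets on a common sphere, adapts the arguments of W\"uthrich \cite{W1,W3} and Lacoin \cite{L2}.

The proof has three parts.
\begin{itemize}
\item In Section \ref{sec:mod} we cap the potential at a slowly growing height and introduce a symmetric version $D$ of $-\log Z$.
\item In Section \ref{sec:conc} we bound the increments of $D$ along spheres (Proposition \ref{prop:main}) and prove Theorem \ref{th:incr}.
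\item In Section \ref{sec:vol} we deduce Theorems \ref{th:plane}, \ref{th:point} and \ref{th:fluct}.
\end{itemize}

\section{Modification of the potential $V$}\label{sec:mod}

The letters $c,C$ denote positive constants that depend only on $d,\gl,A$ and $\nu(\R_+)$. Given a number $M\ge1$, the letter $K$ denotes a quantity of the form $e^{CM}$. All three may change from line to line.

Call a measurable function $q$ \emph{admissible} if $\gl\le q\le\gl+M$ on $\R^d$. For such a $q$, set
\begin{equation}
\cL:=-\tfrac12\Delta+q,\qquad Gf(x):=\bE_x\int_0^\infty e^{-\int_0^tq(B_s)\dd s}f(B_t)\dd t .
\end{equation}
The operator $G=\cL^{-1}$ has a positive symmetric kernel, which is a non-increasing function of $q$, and $G1\le1/\gl$. Define
\begin{equation}
u_y:=G\ind_{B(y)},\qquad \cZ(x,y):=\int_{B(x)}u_y,\qquad D(x,y):=-\log\cZ(x,y).
\end{equation}
The function $D$ is symmetric. If $\tilde q$ is another admissible function, the resolvent identity reads
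\begin{equation}\label{eq:res}
\cZ(x,y)-\tilde\cZ(x,y)=\int\tilde u_x\,(\tilde q-q)\,u_y .
\end{equation}
We write $\bar Z(x,y)$, $\bar Z_L$, $\bar\mu_{x,y}$ and $\bar\mu_L$ for the objects defined with the killing rate $q$ in place of $\gl+V$. The following standard estimates are proved in the appendix.

\begin{lemma}\label{lem:basic}
Let $q$ be admissible and $x,y,z\in\R^d$.
\begin{enumerate}
\item[(a)] If $h\ge0$ solves $\cL h=0$ in the interior of $B(x,R+1)$, then $\sup_{B(x,R)}h\le e^{C_RM}\inf_{B(x,R)}h$.
\item[(b)] Both $u_y(x)$ and $\bar Z(x,y)$ lie between $K^{-1}e^{-D(x,y)}$ and $Ke^{-D(x,y)}$.
\item[(c)] $|D(x,y)-D(z,y)|\le CM(1+|x-z|)$, and $c|x-y|-C\le D(x,y)\le CM(1+|x-y|)$.
\item[(d)] $D(x,y)\le D(x,z)+D(z,y)+CM$.
\item[(e)] If $\tilde q$ is admissible and equals $q$ outside $B(z,A)$, then $|D(x,y)-\tilde D(x,y)|\le CM$.
\end{enumerate}
\end{lemma}

To study the model at scale $L$ we cap the potential, as is done in \cite{L2}. We take
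\begin{equation}\label{eq:choice}
M:=\frac{\log L}{\sqrt{\log\log L}},\qquad q:=\gl+\min(V,M).
\end{equation}
With this choice every factor $K$ is $L^{o(1)}$. The cap has almost no effect on the model.

\begin{proposition}\label{prop:cap}
Take \eqref{eq:choice}. With overwhelming probability, for all $x,y\in B(0,3L)$,
\begin{equation}
\tfrac12\bar Z(x,y)\le Z(x,y)\le\bar Z(x,y),\qquad \tfrac12\bar Z_L\le Z_L\le\bar Z_L,
\end{equation}
and $\mu_{x,y}\le2\bar\mu_{x,y}$, $\mu_L\le2\bar\mu_L$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:tech}, w.o.p.\ $q=\gl+V$ on $B(0,L^2)$. Paths that reach the target without leaving this ball then have the same weight for both killing rates. The other paths have total weight at most $Ce^{-cL^2}$, by \eqref{eq:exit}. This is negligible, since Lemma \ref{lem:basic} gives $\bar Z(x,y)\ge e^{-CML}$ and
\begin{equation}\label{eq:planelow}
\bar Z_L\ge\bar Z(0,(L+1)\be_1)\ge K^{-1}e^{-D(0,L\be_1)}\ge e^{-CML}.
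\end{equation}
This proves the lower bounds. The remaining claims follow because $q\le\gl+V$, so that capping can only increase the weight of a path.
\end{proof}

\section{Concentration inequalities}\label{sec:conc}

The central estimate of the paper is the following. Its right-hand side does not depend on the distance from $x$ to the two targets.

\begin{proposition}\label{prop:main}
Let $M\ge1$ be arbitrary and $q=\gl+\min(V,M)$. If $|y-x|=|y'-x|\ge1$ and $|k|\le1$, then
\begin{equation}\label{eq:main}
\bbE\exp\Big(k\big(D(x,y)-D(x,y')\big)\Big)\le\exp\big(Kk^2|y-y'|\big).
\end{equation}
\end{proposition}

We reduce it to a deterministic inequality.

\begin{lemma}\label{lem:fork}
Let $q$ be smooth and admissible, and let $|y_1|=|y_2|=R\ge1$. Set
\begin{equation}
u:=u_0,\qquad v_i:=\frac{u_{y_i}}{\cZ(0,y_i)},\qquad J(x,x'):=v_1(x)v_2(x')-v_2(x)v_1(x').
\end{equation}
Then
\begin{align}
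\iint_{|x-x'|\le2A}u(x)u(x')\,|J(x,x')|\dd x\dd x'&\le K,\label{eq:fork}\\
\iint_{|x-x'|\le2A}(1+|x|)\,u(x)u(x')\,|J(x,x')|\dd x\dd x'&\le KR.\label{eq:fork2}
\end{align}
\end{lemma}

The product $uv_i$ is the occupation density of a path conditioned to go from $B(0)$ to $B(y_i)$. If the two paths run together over a distance of order $R$, each of the two terms of $J$ contributes a quantity of order $R$ to \eqref{eq:fork}. The lemma says that their difference stays bounded.

\begin{proof}[Proof of Proposition \ref{prop:main}]
By translation invariance we take $x=0$. Set $R:=|y|$.

\medskip\noindent\emph{Step 1: regularization.}
We make three changes to the potential. We keep only the traps centered in a large ball $B(0,N)$. We convolve each $W_r$ with a smooth radial approximate identity supported in $B(0)$. We replace $s\mapsto\min(s,M_0,M)$ by a uniformly close function $\theta:\R_+\to[0,M]$ that is smooth, non-decreasing and $1$-Lipschitz. Thus
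\[
q=\gl+\theta(S),\qquad S:=\sum_iW_{r_i}(\cdot-\go_i),
\]
where the sum is finite and the new shapes are smooth and radial, with $0\le W_r\le A\ind_{B(0,A)}$ and $\int|\nabla W_r|\le A$.

As the regularization is removed, $q$ converges in $L^1_{\rm loc}$ to the original function. By \eqref{eq:res} and the exponential decay of $u_y$, the values $D(0,y)$ and $D(0,y')$ converge too. They are bounded by Lemma \ref{lem:basic}(c). It is therefore enough to prove \eqref{eq:main} for the regularized potential, with a constant $K$ that does not depend on the regularization.

\medskip\noindent\emph{Step 2: differentiating in the angle.}
Let $O_\phi$ be the rotation by the angle $\phi$ in a plane through $0$, $y$ and $y'$, oriented so that $O_{\phi_0}y=y'$ with $\phi_0\in[0,\pi]$. Then $R\phi_0\le\frac\pi2|y-y'|$. The vector field $\zeta(z):=\partial_\phi O_\phi z|_{\phi=0}$ is divergence free, is tangent to the spheres centered at $0$, and satisfies $|\zeta(z)|\le|z|$. Define
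\[
X_\phi(\go):=D(0,O_\phi y),\qquad m(\phi):=\bbE\,e^{k(X_0-X_\phi)} .
\]
The variable $X_\phi$ is a $C^1$ function of the centers $\go_i$, and each gradient $\nabla_{\go_i}X_\phi$ is bounded by a constant that may depend on the regularization. Since the traps are radial, rotating the target is the same as rotating the centers the other way: $X_{\phi+s}(\go)=X_\phi(O_{-s}\go)$. Hence
\[
m'(\phi)=k\,\bbE\Big[e^{k(X_0-X_\phi)}\sum_i\zeta(\go_i)\cdot\nabla_{\go_i}X_\phi\Big].
\]

Fix $\go$ and a mark $r$, and let $\go^z$ be $\go$ with the extra trap $(z,r)$. Define $a(z),b(z)\in[0,1)$ by
\[
1-a(z):=e^{X_0(\go)-X_0(\go^z)},\qquad 1-b(z):=e^{X_\phi(\go)-X_\phi(\go^z)} .
\]
These are the probabilities that each of the two paths escapes the extra trap. By Lemma \ref{lem:basic}(e),
\begin{equation}\label{eq:ab}
1-a\ge K^{-1},\qquad1-b\ge K^{-1}.
\end{equation}
The Mecke formula \cite[Theorem 4.1]{LP} states that $\bbE\sum_if(\go,\go_i,r_i)=\bbE\iint f(\go^z,z,r)\dd z\,\nu(\mathrm dr)$. It gives
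\begin{equation}\label{eq:mecke}
m'(\phi)=k\,\bbE\Big[e^{k(X_0-X_\phi)}\int I(\go,r)\,\nu(\mathrm dr)\Big],\qquad
I(\go,r):=\int_{B(0,N)}\Phi(a,b)\,\zeta\cdot\nabla b\dd z,
\end{equation}
where $\Phi(a,b):=(1-a)^{-k}(1-b)^{k-1}$.

\medskip\noindent\emph{Step 3: removing a gradient.}
For $a,b\in[0,1)$ set
\[
\Xi(a,b):=b\int_0^1\Phi(sa,sb)\dd s,\qquad\Theta(a,b):=\int_0^1s\,(\partial_1\Phi)(sa,sb)\dd s .
\]
Then $\partial_1\Xi=b\,\Theta$. Integrating $\frac{\mathrm d}{\mathrm ds}[s\Phi(sa,sb)]$ over $[0,1]$ shows that $\partial_2\Xi=\Phi-a\,\Theta$. Consequently, as functions of $z$,
\[
\Phi(a,b)\nabla b=\nabla[\Xi(a,b)]+\Theta(a,b)\,(a\nabla b-b\nabla a).
\]
By the divergence theorem, the first term does not contribute to $I$. Moreover $\partial_1\Phi=k(1-a)^{-k-1}(1-b)^{k-1}$, so \eqref{eq:ab} gives $|\Theta|\le K|k|$. Thus
\begin{equation}\label{eq:I}
|I(\go,r)|\le K|k|\int_{\R^d}|z|\,|a\nabla b-b\nabla a|\dd z .
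\end{equation}

\medskip\noindent\emph{Step 4: the determinant appears.}
We use the notation of Lemma \ref{lem:fork} in the environment $\go$, with $y_1=y$ and $y_2=O_\phi y$. Write $W=W_r$. The extra trap raises $q$ by $w_z:=\theta(S+W(\cdot-z))-\theta(S)$, and
\[
0\le w_z\le A\ind_{B(z,A)},\qquad|\nabla_zw_z|\le|\nabla W|(\cdot-z).
\]
Let $G^z$ be the Green operator for $q+w_z$, and let $u^z:=G^z\ind_{B(0)}\le u$. By \eqref{eq:res},
\[
a(z)=\int\kappa_z\,v_1,\qquad b(z)=\int\kappa_z\,v_2,\qquad\text{where }\kappa_z:=w_zu^z .
\]
The same kernel $\kappa_z$ appears in both integrals, and the $v_i$ do not depend on $z$. Therefore
\begin{equation}\label{eq:det}
a\nabla b-b\nabla a=\iint\kappa_z(x)\,\nabla_z\kappa_z(x')\,J(x,x')\dd x\dd x'.
\end{equation}

We have $\nabla_zu^z=-G^z(u^z\nabla_zw_z)$. By Lemma \ref{lem:basic}(b,c), $u$ varies by at most a factor $K$ on $B(z,A)$. If $G_\gl$ denotes the Green operator for the constant rate $\gl$, it follows that
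\[
|\nabla_z\kappa_z(x')|\le Ku(x')\,n(x'-z),\qquad n:=|\nabla W|+\ind_{B(0,A)}\,G_\gl|\nabla W| .
\]
The function $n$ is supported in $B(0,A)$, and $\int n\le A(1+1/\gl)$. Also $\kappa_z\le Au\ind_{B(z,A)}$. Insert these two bounds in \eqref{eq:det}, multiply by $|z|\le A+|x|$, and integrate first over $z$. By \eqref{eq:fork2},
\[
\int|z|\,|a\nabla b-b\nabla a|\dd z\le K\iint_{|x-x'|\le2A}(1+|x|)\,u(x)u(x')\,|J(x,x')|\dd x\dd x'\le KR .
\]
This holds for every $\go$ and $r$. With \eqref{eq:mecke} and \eqref{eq:I} it gives $|m'|\le Kk^2R\,m$. Since $m(0)=1$, we conclude that $m(\phi_0)\le\exp(Kk^2R\phi_0)$, which is \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:fork}]
Call a continuous function $f\ge0$ a \emph{supersolution} if $\cL f\ge0$ in the sense of distributions. Positive constants and the functions $u_y$ are supersolutions. We use three classical facts, whose proofs are recalled in the appendix.
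\begin{enumerate}
\item[(P1)] The minimum of two supersolutions is a supersolution.
\item[(P2)] An integrable supersolution $f$ equals $G\pi$ everywhere, where $\pi=\cL f$ is a finite positive measure.
\item[(P3)] Let $U$ be an open ball with exit time $T$, and set $Hf(x):=\bE_x[e^{-\int_0^Tq(B_s)\dd s}f(B_T)]$. For $f$ as in (P2), one has $f-Hf\le G(\ind_U\pi)$ in $U$.
\end{enumerate}

\medskip\noindent\emph{Step 1: a bounded monotone quantity.}
Define the symmetric function
\[
F(x,x'):=\min\big\{v_1(x)v_2(x'),\ v_2(x)v_1(x')\big\}.
\]
By (P1) and (P2), for each $x'$ there is a positive measure $\pi_{x'}$ such that $F(\cdot,x')=G\pi_{x'}$. Likewise, for each $t>0$ there is a positive measure $\sigma_t$ such that $u\wedge t=G\sigma_t$. On the open set $\{u>t\}$ we have $\cL(u\wedge t)=qt$, so
\begin{equation}\label{eq:sigma}
\sigma_t(\mathrm dx)\ge\gl t\,\ind_{\{u(x)>t\}}\dd x .
\end{equation}
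Set
\[
\Gamma(s,t):=\iint F(x,x')\,\sigma_s(\mathrm dx)\,\sigma_t(\mathrm dx')=\int\Big(\int(u\wedge s)\dd\pi_{x'}\Big)\sigma_t(\mathrm dx'),
\]
where the equality uses the symmetry of $G$. The first expression is symmetric in $(s,t)$, and the second is non-decreasing in $s$. Hence $\Gamma$ is non-decreasing in each variable. It is also bounded by $1$, because $F(x,x')\le v_1(x)v_2(x')$ and
\[
\int v_i\dd\sigma_t=\frac1{\cZ(0,y_i)}\int_{B(y_i)}(u\wedge t)\le1 .
\]
Since $u\wedge2t-u\wedge t\ge t\ind_{\{u\ge2t\}}$, the bound \eqref{eq:sigma} gives
\[
\Gamma(2t,2t)-\Gamma(t,t)\ge\Gamma(2t,t)-\Gamma(t,t)\ge\gl t^2\int\ind_{\{u(x')>t\}}\,\pi_{x'}(\{u\ge2t\})\dd x'.
\]
Sum over $t=2^j$, $j\in\Z$. The left side telescopes, so
\[
\int\sum_{j\in\Z}4^j\,\ind_{\{u(x')>2^j\}}\,\pi_{x'}(\{u\ge2^{j+1}\})\dd x'\le1/\gl .
\]
Let $U_{x'}$ be the open ball of radius $2A+1$ around $x'$. For each $x'$, keep only the index $j$ for which $2^{j+1}\le\inf_{U_{x'}}u<2^{j+2}$. For this index we have $u(x')>2^j$ and $U_{x'}\subset\{u\ge2^{j+1}\}$. Also $2^j\ge u(x')/K$, by Lemma \ref{lem:basic}(b,c). We obtain
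\begin{equation}\label{eq:mass}
\int u(x')^2\,\pi_{x'}(U_{x'})\dd x'\le K .
\end{equation}

\medskip\noindent\emph{Step 2: the measure $\pi_{x'}$ controls $J$.}
Fix $x'$ at distance more than $2A+3$ from both $y_1$ and $y_2$, and let $H$ be the operator of (P3) for $U=U_{x'}$. Put
\[
p_1:=v_2(x')\,v_1,\qquad p_2:=v_1(x')\,v_2,\qquad f:=p_1\wedge p_2=F(\cdot,x'),\qquad h:=p_1-p_2=J(\cdot,x').
\]
The functions $p_i$ solve $\cL p_i=0$ in a neighborhood of the closure of $U$, so $Hp_i=p_i$ in $U$. Since $p_1-f=h^+$ and $p_2-f=h^-$, we have in $U$
\[
f-Hf=\min(p_1-Hf,\ p_2-Hf)=\min(Hh^+,Hh^-).
\]
The functions $Hh^+$ and $Hh^-$ are non-negative solutions in $U$. Their difference is $h$, and $h(x')=0$, so they agree at $x'$. By Harnack's inequality, Lemma \ref{lem:basic}(a), they are within a factor $K$ of each other on $B(x',2A)$. On that ball, therefore,
\[
|h|\le\max(Hh^+,Hh^-)\le K(f-Hf)\le K\,G(\ind_U\pi_{x'}).
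\]
Integrating and using $G1\le1/\gl$, we get
\begin{equation}\label{eq:local}
\int_{B(x',2A)}|J(x,x')|\dd x\le K\,\pi_{x'}(U_{x'}).
\end{equation}

\medskip\noindent\emph{Step 3: conclusion.}
We have $u(x)\le Ku(x')$ when $|x-x'|\le2A$. By \eqref{eq:mass} and \eqref{eq:local}, the points $x'$ considered in Step 2 contribute at most $K$ to \eqref{eq:fork}. The other points form a set of bounded volume. They also contribute at most $K$, because $uv_i\le K$ everywhere by Lemma \ref{lem:basic}(b,d). This proves \eqref{eq:fork}.

Finally, $u_{y_i}\le1/\gl$ and Lemma \ref{lem:basic}(b,c) give $u(x)v_i(x)\le e^{CMR-c|x|}$. If $C'$ is a large enough constant, the region $|x|\ge C'MR$ thus contributes at most $K$ to \eqref{eq:fork2}. On the complementary region $1+|x|\le KR$, and \eqref{eq:fork} applies.
\end{proof}

From now on, $M$ and $q$ are given by \eqref{eq:choice} unless stated otherwise.

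\begin{cor}\label{cor:unif}
For $\gep>0$, let $\cE_L$ be the event that
\begin{equation}\label{eq:unif}
|D(x,y)-D(x,y')|\le L^\gep(1+|y-y'|)^{1/2}
\end{equation}
for all $x,y,y'\in B(0,L^3)$ with $|y-x|=|y'-x|$. Then $\cE_L$ holds with overwhelming probability.
\end{cor}

\begin{proof}
Take one triple with $|y-x|=|y'-x|\ge1$, and apply Proposition \ref{prop:main} with $k=\pm(1+|y-y'|)^{-1/2}$. By Markov's inequality, \eqref{eq:unif} holds with $\gep/2$ in place of $\gep$, except with probability at most $2\exp(K-L^{\gep/2})$. Recall that $K=L^{o(1)}$.

Now take a union bound over the triples in $B(0,2L^3)$ for which $x\in\Z^d$, the radius $|y-x|$ is a positive integer, and $y,y'$ belong to a fixed maximal $1$-separated subset of the corresponding sphere. There are at most $L^C$ of them. Every triple in the statement is within a bounded distance of one of these. By Lemma \ref{lem:basic}(c), passing from one to the other changes $D$ by at most $CM$.
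\end{proof}

\begin{proof}[Proof of Theorem \ref{th:incr}]
The first claim follows from Corollary \ref{cor:unif} with $\gep/2$, Lemma \ref{lem:basic}(b) and Proposition \ref{prop:cap}. For the second, take $M=\max(M_0,1)$, so that $q=\gl+V$ and $|D+\log Z|\le CM$. Then apply Proposition \ref{prop:main} with $k=\pm(1+|y-y'|)^{-1/2}$.
\end{proof}

\section{Volume exponent from fluctuation}\label{sec:vol}

\subsection{Preliminary results}

In this section $\gep\in(0,1/10)$, $L$ is large, and weights refer to the capped rate $q$. We work on the event $\cE_L$.

For any stopping time $T$, the strong Markov property at $T_{B(z)}$ and Lemma \ref{lem:basic}(b,c) give
\begin{equation}\label{eq:cross}
\bE_x\Big[e^{-\int_0^Tq(B_s)\dd s};\ T_{B(z)}\le T<\infty,\ B_T\in B(y)\Big]\le\bar Z(x,z)\sup_{B(z)}\bar Z(\cdot,y)\le Ke^{-D(x,z)-D(z,y)}.
\end{equation}
A compact set $\Sigma\subset B(0,L^3)$ can be covered by $L^C$ unit balls centered on $\Sigma$. Hence the paths from $x$ that hit $\Sigma$ no later than $B(y)$ have weight at most
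\begin{equation}\label{eq:cross2}
L^C\max_{z\in\Sigma}e^{-D(x,z)-D(z,y)} .
\end{equation}

We first compare two targets that are not on the same sphere.

\begin{lemma}\label{lem:growth}
On $\cE_L$, for all $x,y,y'\in B(0,L^2)$ with $|y-x|\ge|y'-x|$,
\begin{equation}
D(x,y)\ge D(x,y')+c\,(|y-x|-|y'-x|)-CL^{2\gep}(1+|y-y'|)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho:=|y'-x|$. If $\rho\le1$, the claim follows from Lemma \ref{lem:basic}(c). Otherwise every path from $y$ to $B(x)$ hits the sphere $\Sigma=\partial B(x,\rho)$. By \eqref{eq:cross2}, some $z\in\Sigma$ satisfies
\[
D(x,y)\ge D(y,z)+D(z,x)-C\log L .
\]
We have $D(y,z)\ge c|y-z|-C$. Since $z$ and $y'$ both lie on $\Sigma$, \eqref{eq:unif} gives
\[
D(z,x)\ge D(y',x)-L^\gep(1+|y-y'|)^{1/2}-L^\gep|y-z|^{1/2}.
\]
To finish, use $L^\gep|y-z|^{1/2}\le\frac c2|y-z|+CL^{2\gep}$ and $|y-z|\ge|y-x|-\rho$.
\end{proof}

Next we bound the cost of a detour from below.

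\begin{lemma}\label{lem:detour}
On $\cE_L$, for all $y,z\in B(0,L^2)$,
\begin{equation}
D(0,z)+D(z,y)\ge D(0,y)+c\,(|z|+|y-z|-|y|)-CL^{2\gep}\big(1+\dist(z,[0,y])\big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $p$ be the point of $[0,y]$ nearest to $z$. Then $|z|\ge|p|$ and $|z-y|\ge|p-y|$. Apply Lemma \ref{lem:growth} to the triples $(0,z,p)$ and $(y,z,p)$, and add the two inequalities. The result follows from $|p|+|y-p|=|y|$ and Lemma \ref{lem:basic}(d).
\end{proof}

We shall use the elementary bound
\begin{equation}\label{eq:pyth}
\sqrt{s^2+h^2}-s\ge\frac{h^2}{2L+h}\qquad(0\le s\le L,\ h\ge0).
\end{equation}
The competition between the cost of a detour and its possible gain is described by functions of the form
\[
\Psi(h):=c\,\frac{h^2}{2L+h}-CL^{2\gep}(1+h)^{1/2}.
\]
Note that $h^2/(2L+h)\ge\frac13\min(h^2/L,h)$. So, whatever the constants $c$ and $C$ are, for large $L$ we have
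\begin{align}
\Psi(h)&\ge\tfrac c6L^{2\xi-1}&&\text{if }h\ge L^\xi,\ \xi<1\text{ and }2\gep<\tfrac32\xi-1,\label{eq:psi1}\\
\Psi(h)&\ge-L^{1/3+3\gep}&&\text{for all }h\ge0.\label{eq:psi2}
\end{align}
For \eqref{eq:psi2}, apply \eqref{eq:psi1} with $\xi=\frac23+\frac53\gep$ when $h\ge L^\xi$, and drop the first term of $\Psi$ otherwise.

\subsection{Proof of Theorem \ref{th:point}}

Choose $\gep$ with $2\gep<\frac32\xi-1$. A path that is not in $\cA_y^\xi$ hits $\Sigma=\partial\cC_y^\xi$ before $B(y)$. Let $z\in\Sigma$, and let $p$ be the point of $[0,y]$ nearest to $z$. Then $|z-p|=L^\xi$, $|z|^2\ge|p|^2+L^{2\xi}$ and $|y-z|\ge|y-p|$. By \eqref{eq:pyth},
\[
|z|+|y-z|-|y|\ge|z|-|p|\ge\frac{L^{2\xi}}{2L+L^\xi}.
\]
Lemma \ref{lem:detour} and \eqref{eq:psi1} now give
\[
D(0,z)+D(z,y)-D(0,y)\ge\Psi(L^\xi)\ge cL^{2\xi-1}.
\]
By \eqref{eq:cross2} and Lemma \ref{lem:basic}(b), on $\cE_L$ we have
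\begin{equation}\label{eq:tube}
\bar\mu_{0,y}\big((\cA_y^\xi)^c\big)\le L^C\exp(-cL^{2\xi-1}).
\end{equation}
Corollary \ref{cor:unif} and Proposition \ref{prop:cap} complete the proof. \qed

\subsection{Proof of Theorem \ref{th:plane}}

Take $\gep$ as above and write $y_L:=L\be_1$. Paths that leave $B(0,L^2)$ before $T_{\cH_L}$ have weight at most $Ce^{-cL^2}$. Any other path that is not in $\cA_L^\xi$ first hits $\Sigma:=\partial\cC^\xi_{y_L}\cap\{z:z\cdot\be_1\le L\}$ and then ends in $\Sigma':=\cH_L\cap B(0,L^2)$. Cover both sets by unit balls, and apply \eqref{eq:cross} with $T=T_{\cH_L}$. With \eqref{eq:planelow} this gives
\begin{equation}\label{eq:plane1}
\bar\mu_L\big((\cA_L^\xi)^c\big)\le e^{-cL^2}+L^C\max_{z\in\Sigma,\,y\in\Sigma'}e^{D(0,y_L)-D(0,z)-D(z,y)} .
\end{equation}

Fix $z\in\Sigma$ and $y\in\Sigma'$, and set $h:=\max(L^\xi,|y-y_L|)$. Then $\dist(z,[0,y])\le2h$. Add Lemma \ref{lem:detour} to Lemma \ref{lem:growth} for the triple $(0,y,y_L)$:
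\[
D(0,z)+D(z,y)-D(0,y_L)\ge c\,(|z|+|y-z|-L)-CL^{2\gep}(1+h)^{1/2}.
\]
The excess length $|z|+|y-z|-L$ has two lower bounds.
\begin{itemize}
\item It is at least $|y|-L$, which by \eqref{eq:pyth} is at least $|y-y_L|^2/(2L+|y-y_L|)$.
\item It is at least $|z|-z\cdot\be_1$, because $|y-z|\ge L-z\cdot\be_1$. This is at least $L^{2\xi}/(2L+L^\xi)$: use \eqref{eq:pyth} if $z\cdot\be_1\ge0$, and $|z|=L^\xi$ otherwise.
\end{itemize}
So the excess length is at least $h^2/(2L+h)$, and
\[
D(0,z)+D(z,y)-D(0,y_L)\ge\Psi(h)\ge cL^{2\xi-1}.
\]
Insert this in \eqref{eq:plane1}, and conclude with Corollary \ref{cor:unif} and Proposition \ref{prop:cap}. \qed

\subsection{Proof of Theorem \ref{th:fluct}}

Let $\ell(L):=-\bbE\log Z(0,L\be_1)$. By Lemma \ref{lem:tech}, $\ell(L)/L$ converges to some $\alpha_\gl\in(0,\infty)$. The same lemma shows that the fourth moments of $\log Z(0,y)$ and $\log Z_L$ grow at most polynomially. The complement of an event of overwhelming probability therefore contributes $o(1)$ to their first two moments. In particular, the variance bounds follow from the two displayed bounds of the theorem.

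\medskip\noindent\emph{Step 1: the random part.}
Let $|y|=L$ and $\xi\in(2/3,1)$, and take $\gep$ with $2\gep<\frac32\xi-1$. Choose $w$ orthogonal to $y$ with $|w|=3L^\xi$, and set
\[
y^*:=\frac w2+\Big(1-\frac{|w|^2}{4L^2}\Big)^{1/2}y .
\]
Then $|y^*|=|y^*-w|=L$, and $y^*$ is within distance $|w|$ of both $y$ and $y+w$. In the sequence of pairs
\[
(0,y),\qquad(0,y^*),\qquad(w,y^*),\qquad(w,w+y),
\]
each step moves one endpoint by at most $|w|$, on a sphere centered at the other endpoint. Hence, on $\cE_L$,
\begin{equation}\label{eq:shift}
|D(0,y)-D(w,w+y)|\le3L^\gep(1+|w|)^{1/2}.
\end{equation}

Let $e^{-Y}$ be the weight of $\cA_y^\xi$, and let $Y'$ be the same quantity with the starting point, the target and the tube translated by $w$. The two tubes are at distance $L^\xi>2A$ from each other, so $Y$ and $Y'$ are independent and have the same law. By \eqref{eq:tube} and Lemma \ref{lem:basic}(b), w.o.p.\ they are within $CM$ of $D(0,y)$ and $D(w,w+y)$ respectively. So \eqref{eq:shift} gives $|Y-Y'|\le L^{\xi/2+2\gep}$ w.o.p.

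If $\mathfrak m$ is a median of $Y$, then $\bbP(|Y-\mathfrak m|>t)\le2\,\bbP(|Y-Y'|>t)$. By Proposition \ref{prop:cap}, it follows that $|\log Z(0,y)+\mathfrak m|\le2L^{\xi/2+2\gep}$ w.o.p. Taking expectations shows that $|\ell(L)-\mathfrak m|\le3L^{\xi/2+2\gep}$. We may take $\xi$ close to $2/3$ and $\gep$ small. Thus, for every $\delta>0$,
\begin{equation}\label{eq:random}
|\log Z(0,y)+\ell(L)|\le L^{1/3+\delta}\qquad\text{w.o.p.}
\end{equation}

\medskip\noindent\emph{Step 2: the deterministic part.}
Let $p:=L\be_1$. For $z$ on the sphere $\Sigma=\partial B(0,L)$ and $h:=|z-p|$, one has $|z-2p|^2=L^2+2h^2$. Apply Lemma \ref{lem:growth} to the triples $(0,z,p)$ and $(2p,z,p)$. With \eqref{eq:pyth} this gives
\[
D(0,z)+D(z,2p)\ge D(0,p)+D(p,2p)+\Psi(h).
\]
Every path from $0$ to $B(2p)$ hits $\Sigma$. So \eqref{eq:cross2}, \eqref{eq:psi2} and Lemma \ref{lem:basic}(d) show that, on $\cE_L$,
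\[
|D(0,2p)-D(0,p)-D(p,2p)|\le2L^{1/3+3\gep}.
\]
By Lemma \ref{lem:basic}(b) and Proposition \ref{prop:cap}, w.o.p.\ each $D$ can be replaced by $-\log Z$, with an error $CM$. Taking expectations, we get $|\ell(2L)-2\ell(L)|\le3L^{1/3+3\gep}$ for all large $L$. Summing over dyadic scales,
\begin{equation}\label{eq:nonrandom}
|\ell(L)-\alpha_\gl L|\le\sum_{j\ge0}2^{-j-1}\big|\ell(2^{j+1}L)-2\ell(2^jL)\big|=O(L^{1/3+3\gep}).
\end{equation}
Since $\delta$ and $\gep$ are arbitrary, \eqref{eq:random} and \eqref{eq:nonrandom} prove the claim for $Z(0,y)$.

\medskip\noindent\emph{Step 3: the hyperplane.}
Covering $\Sigma'=\cH_L\cap B(0,L^2)$ by unit balls gives
\[
\bar Z_L\le Ce^{-cL^2}+L^C\max_{y\in\Sigma'}e^{-D(0,y)} .
\]
For $y\in\Sigma'$, Lemma \ref{lem:growth}, \eqref{eq:pyth} and \eqref{eq:psi2} give $D(0,y)\ge D(0,L\be_1)-L^{1/3+3\gep}$. Together with \eqref{eq:planelow} and Proposition \ref{prop:cap}, this shows that
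\[
|\log Z_L-\log Z(0,L\be_1)|\le2L^{1/3+3\gep}\qquad\text{w.o.p.}
\]
The claim for $Z_L$ follows. \qed

\appendix

\section{Technical estimates}

We collect here the standard facts used above. If $T$ is the exit time from $B(x,r)$, then one coordinate has moved by at least $r/\sqrt d$ at time $T$. Therefore
\begin{equation}\label{eq:exit}
\bE_x\big[e^{-\gl T}\big]\le Ce^{-cr}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:basic}]
(a) Take a ball of radius $1/2$ inside the domain, with exit time $T$. For $x$ in this ball, $h(x)=\bE_x[e^{-\int_0^Tq}h(B_T)]$. The conditional expectation of $T$ given $B_T$ is bounded by a constant. By Jensen's inequality, $e^{-CM}h_0\le h\le h_0$, where $h_0$ is the harmonic function with the same boundary values as $h$. Apply the classical Harnack inequality to $h_0$, along a chain of such balls.

(b) and (c). We have $u_y\le1/\gl$ everywhere. For $|x-y|\le A+5$ we also have
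\[
u_y(x)\ge e^{-2(\gl+M)}\int_1^2\bP_x(B_t\in B(y))\dd t\ge K^{-1}.
\]
Outside $B(y)$, the function $u_y$ solves $\cL u_y=0$. With (a), this gives $u_y(x)\le Ku_y(z)$ whenever $|x-z|\le1$. Integrating over $B(x)$ proves (b) for $u_y$, and chaining proves the two upper bounds in (c). The strong Markov property gives
\[
u_y(x)=\bE_x\big[e^{-\int_0^Tq}\,u_y(B_T);\ T<\infty\big],\qquad T=T_{B(y)}.
\]
This proves (b) for $\bar Z$. With \eqref{eq:exit}, it also proves the lower bound in (c).

(d) The strong Markov property at $T_{B(z)}$ gives $u_y(x)\ge\bar Z(x,z)\inf_{B(z)}u_y$. Now use (b) and (c).

(e) Let $T$ be the hitting time of $B(z,A)$. Then $u_z(x)=\bE_x[e^{-\int_0^Tq}u_z(B_T);\,T<\infty]$, and the same formula holds for $\tilde u_z$ with the same weight. On $B(z,A)$, both $u_z$ and $\tilde u_z$ lie between $K^{-1}$ and $1/\gl$. Hence $|D(x,z)-\tilde D(x,z)|\le CM$ for every $x$. By \eqref{eq:res}, and then by (d) for $\tilde q$,
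\[
\cZ(x,y)\le\tilde\cZ(x,y)+Ke^{-\tilde D(x,z)-D(z,y)}\le\tilde\cZ(x,y)+Ke^{-\tilde D(x,z)-\tilde D(z,y)}\le K\tilde\cZ(x,y).
\]
Exchanging $q$ and $\tilde q$ gives the reverse inequality.
\end{proof}

\begin{proof}[Proof of {\rm(P1)--(P3)}]
A continuous $f\ge0$ is a supersolution if and only if $e^{-\int_0^tq}f(B_t)$ is a supermartingale from every starting point. This gives (P1).

For (P2), testing $\pi=\cL f$ against cutoff functions gives $\pi(\R^d)=\int qf<\infty$. The difference $g=f-G\pi$ is integrable and satisfies $(-\frac12\Delta+\gl+M)g=(\gl+M-q)g$. Hence $\|g\|_1\le\frac M{\gl+M}\|g\|_1$, so $g=0$ almost everywhere. Both $f$ and $G\pi$ are excessive for the killed process, so they agree everywhere.

For (P3), the strong Markov property gives $f-Hf=G_U\pi$ in $U$. Here $G_U$ is the Green operator of the process killed also on leaving $U$, and $G_U\pi\le G(\ind_U\pi)$.
\end{proof}

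\begin{lemma}\label{lem:tech}
The following hold.
\begin{enumerate}
\item[(i)] With overwhelming probability, $V\le\log L/\sqrt{\log\log L}$ on $B(0,L^2)$.
\item[(ii)] $\bbE\sup_{x\in B(0)}|\log Z(x,y)|^4\le C(1+|y|)^{d+4}$, and $\bbE|\log Z_L|^4\le C(1+L)^{d+4}$.
\item[(iii)] $-L^{-1}\bbE\log Z(0,L\be_1)$ converges to a limit in $(0,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On a unit ball, $V\le A\mathcal N$, where $\mathcal N$ is the number of trap centers in the concentric ball of radius $A$. This is a Poisson variable with bounded mean, so $\bbP(\mathcal N\ge n)\le(C/n)^n$. For $n=A^{-1}\log L/\sqrt{\log\log L}$, the right side is smaller than any power of $L$. Take a union bound over $O(L^{2d})$ unit balls.

(ii) Let $s=|y-x|$. With $\bP_x$-probability at least $e^{-C(1+s)}$, the path stays within distance $1$ of the point that moves from $x$ to $y$ at unit speed, up to time $s$. Hence, for $x\in B(0)$,
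\[
0\le-\log Z(x,y)\le C(1+|y|)\Big(1+\sup_{B(0,|y|+3)}V\Big).
\]
By the argument for (i), the supremum has fourth moment at most $C(1+|y|)^d$. For the hyperplane, use $1\ge Z_L\ge Z(0,(L+1)\be_1)$.

(iii) Set $\ell^*(L):=\bbE\sup_{x\in B(0)}\big(-\log Z(x,L\be_1)\big)$. This function is locally bounded by (ii), and it is subadditive by the strong Markov property. So $\ell^*(L)/L$ converges to a finite limit, which is positive by \eqref{eq:exit}. For $L\ge4$, apply Lemma \ref{lem:basic}(a) to $Z(\cdot,L\be_1)$ in $B(0,2)$, with the integrable variable $1+\sup_{B(0,2)}V$ in place of $M$. It shows that $\ell^*(L)+\bbE\log Z(0,L\be_1)$ stays bounded.
\end{proof}

\end{document}
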